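\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HH}{H}
\newcommand\Torelli{\mathcal{I}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\bs{\mathbin{\natural}}
\newcommand\tS{\widetilde{\Sigma}}

\title{Generating the Torelli groups of finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Answering a question of Grunewald, Larsen, Lubotzky, and Malestein in large genus, we prove that
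the kernels of the Prym representations of the mapping class group are finitely generated. For a
fixed deck group and a fixed number of branch points, the minimal number of generators of the
Torelli group of a cover grows like the cube of the genus. The proof borrows a handle-moving idea
of Putman in one step and does not require a base case.
\end{abstract}

\section{Introduction}

Let $X$ be a closed connected oriented surface with a faithful orientation-preserving action of a
finite group $G$, and let $g$ be the genus of $X/G$. Write $\Mod(X)^G$ for the group of mapping
classes represented by diffeomorphisms that commute with $G$. Up to finite groups, this is the
mapping class group of $X/G$ with its branch points marked. The {\em Torelli group of the cover},
written $\Torelli(X)^G$, consists of the elements of $\Mod(X)^G$ that act trivially on
$\HH_1(X;\Z)$. For $G=1$ it is the classical Torelli group $\Torelli_g$.

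\paragraph{Prym representations.}
Every finite-dimensional $\Q[G]$-module $W$ gives a representation $\rho_W$ of $\Mod(X)^G$ on
$\Hom_G(W,\HH_1(X;\Q))$. These {\em Prym representations} were studied by Looijenga \cite{Lo1} for
abelian $G$ and by Putman and Wieland \cite{PW} in general. Grunewald, Larsen, Lubotzky, and
Malestein \cite{GLLM} showed that many of them have arithmetic image, and Looijenga \cite{Lo2}
later extended their theorem.

\paragraph{Finite generation of the kernels.}
Johnson \cite{J2} proved that $\Torelli_g$ is finitely generated for $g\geq 3$, and Putman
\cite{P1} reduced the number of generators to $O(g^3)$. In \cite[\S 1]{GLLM}, the kernels of the
irreducible Prym representations of unbranched covers are called generalized Torelli subgroups,
and it is asked whether they, or even one of them, are finitely generated. Since then, finite
generation has been proved for terms of the Johnson filtration \cite{EH,CEP}, for Torelli groups of
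surfaces with two boundary components \cite{St}, and for the stable homology of $\Torelli_g$
\cite{Ga}. All of these results concern the trivial cover, and we know of no published answer to
the question for a nontrivial irreducible $W$.

\paragraph{Main theorem.}
We answer it affirmatively for every $G$ and $W$ once the genus is large, and we allow branching.

\begin{maintheorem}\label{thm:A}
For every finite group $G$ and every $b\geq 0$ there are constants $g_0$ and $\kappa$ with the
following property. If $X\to X/G$ has at most $b$ branch points and $g\geq g_0$, then
\begin{enumerate}
\item $\ker(\rho_W)$ is finitely generated for every finite-dimensional $\Q[G]$-module $W$, and
\item the minimal number of generators of $\Torelli(X)^G$ lies between $g^3$ and $\kappa g^3$.
\end{enumerate}
\end{maintheorem}

\noindent
Taking $W=\Q[G/G']$ gives the action on the homology of $X/G'$, so irregular covers are included.

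Theorem \ref{thm:A} follows from a statement about surfaces with boundary. Let
$\Sigma=\Sigma_{g,n}$ have genus $g$ and $n\geq 1$ boundary components, and let
$q\colon\tS\to\Sigma$ be the cover given by a surjection $\mu\colon\pi_1(\Sigma)\to G$. Choose a
set $\mathcal B$ consisting of one point from each boundary component. Define
$\Torelli_\mu(\Sigma)$ to be the group of mapping classes of $\Sigma$ having a lift that fixes
$\partial\tS$ pointwise and acts trivially on $\HH_1(\tS,q^{-1}(\mathcal B);\Z)$. Below, $\bs$
denotes boundary connected sum.

\begin{maintheorem}\label{thm:B}
For every $G$ and $n\geq 1$ there are constants $h$ and $\kappa$ with the following property. If
$g\geq h+3$, then there is a decomposition
$\Sigma_{g,n}=\Sigma_0\bs T_1\bs\cdots\bs T_{g-h}$, where the $T_i$ are one-holed tori on which
$\mu$ is trivial, such that $\Torelli_\mu(\Sigma_{g,n})$ is generated by the subgroups
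\[\Torelli_\mu(\Sigma_0\bs T_i\bs T_j\bs T_k),\qquad 1\leq i<j<k\leq g-h.\]
Each of these subgroups can be generated by $\kappa$ elements.
\end{maintheorem}

\begin{remark}
For $G=1$, this is the Torelli group of \cite{P0} attached to the indiscrete partition of the
boundary. Stylianakis \cite{St} proved that it is finitely generated for $n=2$ and $g\geq 3$.
Theorem \ref{thm:B} treats every $n$, but only in large genus.
\end{remark}

\paragraph{Handle graphs.}
In \cite{P1}, the group $\Torelli_g$ acts with a single orbit of edges
on a connected graph of curves in prescribed homology classes, so it is generated by two
stabilizers. These are then broken into pieces supported on smaller subsurfaces, with motions of a
handle standing in for inner automorphisms. Our proof has a step resembling the first, and it borrows the handle motions from the second. In \S\ref{sec:graph} we act on a
graph of handles on which a given homomorphism vanishes, and in \S\ref{sec:stable} we use the
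motions of one handle to generate the pushes of another.

\paragraph{No base case.}
The induction in \cite{P1} ends with Johnson's theorem that $\Torelli_3$ is finitely generated.
Nothing of the kind is available for covers. Instead, we set aside thirteen disjoint subsurfaces,
called blocks, whose mapping class groups commute with each other. We show in \S\ref{sec:local}
that conjugation by a generator can be traded for conjugation by elements of a block that is not
otherwise involved. The main input is a bordism argument that reduces this to the third homology of
a virtually abelian group, which is also the source of the exponent $3$. In \S\ref{sec:main}, we
use these trades to spread a long conjugator over the blocks until all its parts are short.

\paragraph{Other sources.}
Markings and complexes of vanishing subsurfaces are taken from \cite{P2}, and the pigeonhole
argument of Lemma \ref{lem:pigeon} is due to Dunfield and Thurston \cite{DT}. The homomorphism
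$\tau$ of \S\ref{sec:stable} is a version of the Johnson homomorphism \cite{J1,BFP}. Our analysis
of its kernel is an analogue, one dimension higher, of the stable classification of maps from
surfaces in \cite{Liv,DT}, and it uses Lickorish's description of surgery by Dehn twists
\cite{Li}. Lowering a sum of squares as in Lemma \ref{lem:commute} is familiar from the theory of
BNS invariants \cite{BNS,EF}.

\paragraph{Limits of the theorem.}
We do not compute $g_0$, and the question of \cite{GLLM} remains open when $g$ is small compared
with $G$. Some restriction on the genus is needed, since $\Torelli_2$ is not finitely generated
\cite{MM}. Finiteness of $G$ matters as well: Church and Farb \cite{CF} showed that the kernel of
the Magnus representation, which comes from the universal abelian cover, is not finitely generated.

\section{Marked surfaces}\label{sec:marked}

This section fixes notation and proves two lemmas about covers. Apart from $X$ and $X/G$, all
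surfaces are compact, connected, and oriented and have nonempty boundary. Mapping classes fix the
boundary pointwise, and $t_\gamma$ is the Dehn twist about $\gamma$. We refer to \cite{FM} for the
Birman exact sequence and the change of coordinates principle.

\subsection{Markings and sums}

A {\em marking} of $\Sigma$ is a homomorphism $\nu\colon\pi_1(\Sigma)\to\Lambda$, which we also
regard as a map $\Sigma\to K(\Lambda,1)$. A loop or connected subsurface is {\em null} if $\nu$ is
trivial on it. Let $\Mod_\nu(\Sigma)$ be the group of $f\in\Mod(\Sigma)$ such that
$f(\gamma)\cdot\gamma^{-1}$ is null for all paths $\gamma$ with endpoints on $\partial\Sigma$.
Equivalently, $\nu\circ f$ is homotopic to $\nu$ rel boundary. We then say that $f$
{\em preserves} $\nu$. This depends only on $\ker(\nu)$. If a mapping class of a subsurface
preserves the restricted marking, then its extension by the identity preserves $\nu$.

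A {\em sum} $\Sigma=Y_0\bs\cdots\bs Y_r$ is formed by attaching the {\em pieces} $Y_i$, in order,
to disjoint intervals in the boundary of a disc. With the basepoint in the disc, $\pi_1(\Sigma)$ is
the free product of the $\pi_1(Y_i)$. A set $J$ of pieces determines a {\em subsum} $\Sigma_J$, and
we view $\Mod(\Sigma_J)$ as a subgroup of $\Mod(\Sigma)$. If $J$ consists of consecutive pieces and
$I\cap J=\emptyset$, then $\Sigma_I$ and $\Sigma_J$ can be isotoped apart, so their mapping class
groups commute.

A {\em handle} is a one-holed torus with two chosen simple closed curves $y$ and $z$ that meet
once. Write $T^m=T_1\bs\cdots\bs T_m$ for a sum of $m$ null handles, with curves $y_i,z_i$. For a
marked surface $Y$, let $Y^{+m}$ be the result of attaching $T^m$ along a chosen interval of
$\partial Y$.

\subsection{Pushes}

Let $U\subset\Sigma$ be a subsurface with one boundary component. A {\em push of $U$} is an element
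of the disc-pushing subgroup for the boundary circle $\partial U$ of $\overline{\Sigma\setminus U}$.
Cutting along a nonseparating simple closed curve $y$ creates two boundary circles, the {\em feet}
of $y$. A {\em foot push of $y$} is the image in $\Mod(\Sigma)$ of an element of the disc-pushing
subgroup for one foot. A push is determined by its underlying loop up to a power of
$t_{\partial U}$ or $t_y$. We use three standard facts.
\begin{itemize}
\item[(P1)] If $U$ is null, then all pushes of $U$ preserve $\nu$.
\item[(P2)] Let $z$ meet $y$ once. Modulo the normal closure of $y$, a foot push of $y$ along $w$
fixes the paths disjoint from $y$ and multiplies $z$ by a conjugate of $w^{\pm1}$. So if $y$ is
null, the push preserves $\nu$ exactly when $w$ is null. We then call it a {\em null foot push}.
\item[(P3)] The pushes of a boundary circle act transitively on isotopy classes of embedded arcs
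from a given point of another boundary circle to a given point of this one. (Drag the circle back
along one arc and out along the other.)
\end{itemize}
Suppose that $\nu$ is surjective on one piece of a sum and that another piece is a handle with $y$
null. By (P2), a diffeomorphism changes $\nu(z)$ to any prescribed value without changing the
marking of the other pieces. We call this {\em sliding}.

\subsection{Covers}

The letter $\mu$ always denotes a marking by $G$. Let $q\colon\tS\to\Sigma$ be the associated
$G$-cover and set $M=\HH_1(\tS,q^{-1}(\mathcal B);\Z)$. Each element of $\Mod_\mu(\Sigma)$ has a
unique lift fixing $\partial\tS$ pointwise, so $\Mod_\mu(\Sigma)$ acts on $M$, with kernel
$\Torelli_\mu(\Sigma)$. Put $R=\ker(\mu)$ and let
\[\bar\mu_\Sigma\colon\pi_1(\Sigma)\longrightarrow\pi_1(\Sigma)/[R,R]\]
be the projection. Then $\Torelli_\mu(\Sigma)=\Mod_{\bar\mu_\Sigma}(\Sigma)$. For a subsum
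$\Sigma_J$, the group $R\cap\pi_1(\Sigma_J)$ is a free factor of $R$, so
$\Torelli_\mu(\Sigma_J)=\Torelli_\mu(\Sigma)\cap\Mod(\Sigma_J)$. Likewise
$\Mod_\mu(\Sigma_J)=\Mod_\mu(\Sigma)\cap\Mod(\Sigma_J)$.

For a $\mu$-null subsurface $U$ with one boundary component, set $H_U=\HH_1(q^{-1}(U);\Z)$. The
intersection form is unimodular on $H_U$, so $M=H_U\oplus H_U^\perp$.

Let $Z$ be a sum of $|G|$ handles whose $y$-curves are null and whose $z$-curves are sent by $\mu$
to the different elements of $G$. We treat $Z$ as a single piece. In the next lemma, $\bar\mu_Y$ is
extended to $Y^{+m}$ by declaring the new handles null.

\begin{lemma}\label{lem:copy}
Let $Y$ be marked by $G$ and let $m\geq 1$. There is an $r$ such that for every
$p\in\Mod_{\bar\mu_Y}(Y^{+m})$ there is an $a\in\Mod_\mu(Z^{+(m+r)})$ with the following property.
If $Y^{+m}$ and $Z^{+(m+r)}$ are subsums of a sum $\Sigma$, and the $m$ new handles of the first
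are the first $m$ new handles of the second, then $pa^{-1}\in\Torelli_\mu(\Sigma)$.
\end{lemma}

\begin{proof}
Put $U=T^m$. Remove a disc in $Y\times\{1\}$ from the boundary of the handlebody $Y\times[0,1]$.
The result is a marked surface $\widehat Y$ that contains $Y\times\{0\}$ and is a sum of $r$
handles with null $y$-curves, for some $r$. Sliding gives $Z\bs\widehat Y\cong Z^{+r}$. Hence
$Z^{+(m+r)}$ contains a copy of $Y$ disjoint from $U$ such that the complement of $Y\cup U$ is
connected and contains a copy of $Z$. Join $Y$ to $U$ by a band. This gives an embedding
$\iota\colon Y^{+m}\to Z^{+(m+r)}$ that is the identity on $U$. By routing the band over a suitable
handle of the copy of $Z$, we arrange that $\iota$ lifts to a $G$-map of covers that is the
identity over $U$. Let $a$ be the extension of $\iota p\iota^{-1}$ by the identity.

A loop in $Y^{+m}$ is $\bar\mu_Y$-null exactly when it is $\mu$-null and its lifts have homology
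classes in $H_U$. Therefore $p$ and $a$ preserve $\mu$, and each moves every element of $M$ by an
element of $H_U$. So they preserve $H_U$ and $H_U^\perp$, and they are the identity on $H_U^\perp$.
By construction they agree on $H_U$.
\end{proof}

\subsection{Closing up}

Assume that $\mu$ is surjective. Gluing discs to $\partial\tS$ gives a closed $G$-surface $X$ and a
homomorphism $\Mod_\mu(\Sigma)\to\Mod(X)^G$. We will use the following theorem, along with the fact
that arithmetic groups are finitely presented \cite{BS}.

\begin{theorem}[{Looijenga, \cite[Theorem 1.1]{Lo2}}]\label{thm:looijenga}
Suppose that $X\to X/G$ is trivial over a subsurface homeomorphic to $\Sigma_{2,1}$ that contains
no branch point. Then the image of $\Mod(X)^G$ has finite index in the centralizer of $G$ in
$\Sp(\HH_1(X;\Z))$.
\end{theorem}

\begin{lemma}\label{lem:close}
Let $\Sigma=\Sigma_{g,n}$ and let $\mu$ be surjective.
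\begin{itemize}
\item[(a)] The image of $\Mod_\mu(\Sigma)$ in $\Mod(X)^G$ has index at most $(n|G|)!$.
\item[(b)] The kernel of $\Mod_\mu(\Sigma)/\Torelli_\mu(\Sigma)\to\Sp(\HH_1(X;\Z))$ is nilpotent
and has $O(g)$ generators, with a constant depending only on $G$ and $n$.
\item[(c)] If $\Sigma$ contains a null copy of $\Sigma_{2,1}$, then $\Torelli_\mu(\Sigma)$ is the
normal closure in $\Mod_\mu(\Sigma)$ of a finite set.
\end{itemize}
\end{lemma}

\begin{proof}
There are at most $n|G|$ glued discs, and their centers include all points with nontrivial
stabilizer. After an equivariant isotopy, any equivariant diffeomorphism of $X$ permutes the
centers. If it fixes them all, it can be equivariantly isotoped to be the identity on the discs.
This proves (a).

Filter $M$ by the span of the boundary curves and by $\HH_1(\tS;\Z)$. The middle quotient is
$\HH_1(X;\Z)$, of rank $O(g)$. The other two quotients have rank at most $n|G|$ and are acted on
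trivially. So the kernel in (b) is a subgroup of a block unipotent group of Hirsch length $O(g)$,
which proves (b). By (a), (b), and Theorem \ref{thm:looijenga}, the group
$\Mod_\mu(\Sigma)/\Torelli_\mu(\Sigma)$ is finitely presented under the hypothesis of (c). As
$\Mod_\mu(\Sigma)$ has finite index in $\Mod(\Sigma)$, it is finitely generated, and (c) follows.
\end{proof}

\section{The null handle graph is connected}\label{sec:graph}

This section is devoted to the following lemma, which allows us to remove null handles one at a
time.

\begin{lemma}\label{lem:remove}
There is a constant $c\geq 5$, depending only on $G$, with the following property. Let $Y$ be
marked by $G$, let $m>c$, and put $\Sigma=Y^{+m}$ and $\Sigma'=Y^{+(m-1)}$. Then
\begin{itemize}
\item[(a)] $\Mod_\mu(\Sigma)$ is generated by $\Mod_\mu(\Sigma')$, by $\Mod(T_{m-1}\bs T_m)$, and
by the pushes of $T_m$;
\item[(b)] $\Torelli_\mu(\Sigma)$ is the normal closure of $\Torelli_\mu(\Sigma')$ in
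$\Mod_\mu(\Sigma)$.
\end{itemize}
\end{lemma}

\begin{definition}
For a marking $\nu$ of $\Sigma$ and $k\geq 1$, the {\em null handle graph} $\mathcal H_k(\nu)$ has
a vertex for each isotopy class of null subsurfaces homeomorphic to $\Sigma_{k,1}$. Two vertices
span an edge if they have disjoint representatives.
\end{definition}

Say that a group has {\em size at most $e$} if it has a normal subgroup of index at most $e$ that
is free abelian of rank at most $e$.

\begin{lemma}\label{lem:pigeon}
For all $e$ and $k$ there is an $\ell$ such that every marking of $\Sigma_{\ell,1}$ by a group of
size at most $e$ has a null subsurface homeomorphic to $\Sigma_{k,1}$.
\end{lemma}

\begin{proof}
Consider first a group of order at most $e$. In a sum of $e$ handles, two of the products
$y_1\cdots y_i$ with $0\leq i\leq e$ have the same image. So some $y_{i+1}\cdots y_j$ is null. With
the $y_i$ oriented consistently, this loop is represented by a nonseparating simple closed curve.
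Thus $\Sigma_{e^2,1}$ contains a sum of $e$ handles with null $y$-curves. The same argument applied
to their $z$-curves gives a null simple closed curve meeting one of the $y$-curves once, and hence
a null handle. Joining disjoint null handles by bands gives null subsurfaces of any desired genus.

In general, apply this to the finite quotient. It remains to treat a marking by $\Z^e$. A
homomorphism $\HH_1(\Sigma_{\ell,1};\Z)\to\Z$ is a multiple of intersection with a nonseparating
simple closed curve, so it vanishes on a copy of $\Sigma_{\ell-1,1}$. Apply this $e$ times.
\end{proof}

\begin{lemma}\label{lem:connected}
Let $\nu$ be a marking of $\Sigma$ by a group of size at most $e$. If the genus of $\Sigma$ is
large in terms of $e$ and $k$, then $\mathcal H_k(\nu)$ is connected and $\Mod_\nu(\Sigma)$ acts
transitively on its oriented edges.
\end{lemma}

\begin{proof}
Take $\ell$ from Lemma \ref{lem:pigeon}. By \cite[Theorem D]{P2}, in genus at least $2\ell+1$ any
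two copies of $\Sigma_{\ell,1}$ in $\Sigma$ are joined by a sequence of such subsurfaces in which
consecutive terms are disjoint up to isotopy. Given two vertices, choose a copy of
$\Sigma_{\ell,1}$ disjoint from each, join these copies by such a sequence, and choose a vertex
inside each term. This proves connectivity.

Two adjacent vertices lie in a null copy of $\Sigma_{2k,1}$, and a mapping class supported there
takes one to the other. So $\Mod_\nu(\Sigma)$ is transitive on vertices. The genus bound does not
depend on the number of boundary components, so we can apply this to the complement of a vertex. It
follows that the stabilizer of a vertex is transitive on its neighbors.
\end{proof}

\begin{lemma}\label{lem:generate}
In the situation of Lemma \ref{lem:connected}, suppose that $\Sigma=\Sigma^\circ\bs U$ with
$U\cong\Sigma_{k,1}$ null, and let $U'\supset U$ be a null copy of $\Sigma_{2k,1}$. Then
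$\Mod_\nu(\Sigma)$ is generated by $\Mod_\nu(\Sigma^\circ)$, by $\Mod(U')$, and by the pushes
of $U$.
\end{lemma}

\begin{proof}
The stabilizer of $U$ and $\Mod(U')$ generate a subgroup whose orbit of $U$ contains all neighbors
of $U$. By connectivity this orbit contains every vertex, so the subgroup is $\Mod_\nu(\Sigma)$. By
the Birman exact sequence, an element of the stabilizer is a product of an element of $\Mod(U)$, a
push of $U$, and an element of $\Mod(\Sigma^\circ)$. The first two factors preserve $\nu$, so the
third does too.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:remove}]
Choose $c\geq 5$ so that Lemma \ref{lem:generate} applies in genus at least $c$, for $e=2|G|$ and
$k\leq 2$. Part (a) is then the case $\nu=\mu$ and $U=T_m$.

For (b), let $L$ be the normal closure of $\Torelli_\mu(\Sigma')$. Write $\Sigma^{(i)}$ for the
subsum that omits $T_i$. Some $\sigma_i\in\Mod(T_i\bs\cdots\bs T_m)$ takes $\Sigma^{(i)}$ to
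$\Sigma^{(m)}=\Sigma'$, so $L$ contains $\Torelli_\mu(\Sigma^{(i)})$ for every $i$.

Let $\nu$ be the marking whose kernel consists of the loops in $R$ with lifts orthogonal to
$H_{T_m}$. Its image is an extension of $G$ by $\Z^{2|G|}$. The group $\Mod_\nu(\Sigma)$ contains
$\Torelli_\mu(\Sigma)$. It also acts trivially on $H_{T_m}$: for $f$ in this group, $x\in M$, and
$u\in H_{T_m}$, we have
\[\langle x,f^{-1}u-u\rangle=\langle fx-x,u\rangle=0,\]
and Poincar\'e--Lefschetz duality gives $f^{-1}u=u$. We claim that
\begin{equation}\label{eq:inclusion}
\Mod_\nu(\Sigma)\subset L\cdot\Mod_\mu(\Sigma').
\end{equation}
This gives (b), since $\Torelli_\mu(\Sigma)\cap\Mod_\mu(\Sigma')\subset L$.

The right side of \eqref{eq:inclusion} is a group, so it suffices to check the generators of Lemma
\ref{lem:generate} for $U=T_{m-2}\bs T_{m-1}$ and $U'=T_{m-4}\bs\cdots\bs T_{m-1}$. The group
$\Mod(U')$ and the pushes of $U$ along loops in $\Sigma'$ lie in $\Mod_\mu(\Sigma')$. Pushes of $U$
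along loops in $T_m$ can be taken in the Torelli group of the $\mu$-null surface $U\bs T_m$, so
they lie in $\Torelli_\mu(\Sigma^{(1)})\subset L$.

Finally, consider $p\in\Mod_\nu(\Sigma^\circ)$, and put $\sigma=\sigma_{m-1}$. Then
$\sigma p\sigma^{-1}\in\Mod_\mu(\Sigma')$. Both $p$ and $\sigma$ preserve
$H=H_{T_{m-1}}\oplus H_{T_m}$ and $H^\perp$. Moreover, $p$ is the identity on $H$ and $\sigma$ is
the identity on $H^\perp$. So $p\sigma p^{-1}\sigma^{-1}$ acts trivially on $M$. It is supported on
$\Sigma^{(m-2)}$ and therefore lies in $L$. Thus $p\in L\cdot\Mod_\mu(\Sigma')$.
\end{proof}

\section{Generating the stable stabilizer of a marking}\label{sec:stable}

Throughout this section, $\nu\colon\pi_1(\Sigma)\to\Lambda$ is surjective. Set
\[P=P(\Sigma,\nu)=\bigcup_{m\geq 0}\Mod_\nu(\Sigma^{+m}).\]
For $f\in\Mod_\nu(\Sigma^{+m})$, form a closed $3$-manifold from the mapping torus of $f$ by
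collapsing the circle through each boundary point of $\Sigma^{+m}$. A homotopy rel boundary from
$\nu$ to $\nu\circ f$ maps this manifold to $K(\Lambda,1)$, and by asphericity the choice of
homotopy does not matter. Let $\tau(f)\in\HH_3(\Lambda;\Z)$ be the image of the fundamental class.
The class $\tau(f)$ is additive in $f$, natural in $\Lambda$, and unchanged when $f$ is extended by
the identity to a larger marked surface. We obtain a homomorphism
$\tau\colon P\to\HH_3(\Lambda;\Z)$, about which we will prove the following.

\begin{lemma}\label{lem:stable}
Let $\mathcal W$ generate $\pi_1(\Sigma)$ and let $\mathcal R$ normally generate $\ker(\nu)$. The
homomorphism $\tau$ is surjective, and its kernel is contained in the subgroup $E'$ of $P$
generated by
\begin{itemize}
\item the groups $\Mod(T^m)$ for $m\geq 1$,
\item one push of $T_1$ in $\Sigma^{+1}$ along each $w\in\mathcal W$, and
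\item one foot push of $y_1$ in $\Sigma^{+1}$ along each $r\in\mathcal R$.
\end{itemize}
\end{lemma}

Let $E\subset P$ be generated by the groups $\Mod(T^m)$ together with all pushes of the $T_i$ and
all null foot pushes of the $y_i$, in all the surfaces $\Sigma^{+m}$. Conjugation by $\Mod(T^m)$
can take any foot of any $y_i$ or $z_i$ to any other, and it can take any $T_i$ to any $T_j$. We
prepare the proof with three lemmas about $E$. The first plays the role of the handle-moving
argument in \cite[\S 4]{P1}.

\begin{lemma}\label{lem:E}
We have $E=E'$.
\end{lemma}

\begin{proof}
Fix $m\geq 2$. The pushes of $T_1$ in $\Sigma^{+m}$ are generated by those along $\mathcal W$ and
those supported on $T^m$, so they lie in $E'$. It remains to treat the null pushes of one foot
of~$y_2$.

Cut along $y_2$, cap that foot with a disc, and let $\pi$ be the fundamental group of the result,
based in the disc. Let $L\subset\pi$ be the subgroup of loops whose foot pushes lie in $E'$. It
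contains all loops coming from $T^m$, and it is invariant under the elements of $E'$ that preserve
$y_2$ and its feet. Write $\pi=\pi^0*\pi_1(T_1)$, where $\pi^0$ is represented by loops that avoid
$T_1$. Let $K$ be the normal closure of $\pi_1(T_1)$.

We first show that $K\subset L$. The group $K$ is generated by the groups $w\pi_1(T_1)w^{-1}$,
where $w$ is a generic immersed path from the basepoint to $\partial T_1$ in the complement of
$T_1$. If $w$ is embedded, then (P3) and invariance under pushes of $T_1$ show that this group lies
in $L$. Otherwise, consider the last time that $w$ passes through a double point, and write
$w=w_1w_2w_3$, where $w_1$ ends at the first visit to that point and $w_3$ starts at the second.
Drag the earlier strand along $w_3$ and across $T_1$. This gives a path $w'$ with one fewer double
point, and
\[w=(w_1w_3)(\partial T_1)^{\pm1}(w_1w_3)^{-1}\cdot w'.\]
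The path $w_1w_3$ also has fewer double points than $w$. Induction on the number of double points
now gives $w\pi_1(T_1)w^{-1}\subset L$.

Next, let $r\in\pi^0$ be an element of $\mathcal R$ or a loop coming from $T^m$. Then $E'$ contains
a foot push $f$ of $y_1$ along $r$ that preserves $y_2$ and its feet. For $u\in\pi^0$ we have
$uz_1u^{-1}\in K\subset L$, so $f(uz_1u^{-1})\in L$. By (P2), as $u$ varies these elements run
through all conjugates of $r^{\pm1}$ modulo $K$. Such elements $r$, together with $K$, normally
generate the kernel of $\pi\to\Lambda$. So $L$ contains that kernel.
\end{proof}

\begin{lemma}\label{lem:normal}
The group $E$ contains the Dehn twists about all null simple closed curves, and it is normal
in $P$.
\end{lemma}

\begin{proof}
Let $\gamma\subset\Sigma^{+m}$ be a null simple closed curve. Put $y=y_{m+1}$ and $z=z_{m+1}$, and
let $\gamma'$ be a band sum of $\gamma$ and $y$ along a band disjoint from $z$. Up to a power of
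$t_y$, the element $t_\gamma t_{\gamma'}^{-1}$ is a null foot push of $y$. Both $y$ and $\gamma'$
meet $z$ once, so by (P3) a foot push $f$ of $z$ takes $y$ to $\gamma'$. Since $y$ and $\gamma'$
are null, (P2) shows that $f$ is null. Thus $t_{\gamma'}=ft_yf^{-1}\in E$, and so $t_\gamma\in E$.

Now let $p\in\Mod_\nu(\Sigma^{+m})$. The group $E$ is generated by twists about null curves, pushes
of the $T_i$ with $i>m$, and null foot pushes of the $y_i$ with $i>m$. Conjugation by $p$ preserves
each of these three sets.
\end{proof}

Let $C_m$ be the compression body obtained from $\Sigma^{+m}\times[0,1]$ by attaching $2$-handles
along the curves $y_i\times\{0\}$. Its top is $\Sigma^{+m}$ and its bottom is a copy of $\Sigma$. A
{\em meridian system} is a set of $m$ disjoint curves in the top that bound discs cutting $C_m$
into a product. Any two meridian systems are related by isotopies and {\em band slides}, which
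replace one curve by its band sum with another; see \cite[Appendix B]{Bo} or \cite[\S 2]{Ju}.

\begin{lemma}\label{lem:compression}
Let $\mathcal C$ be the group of $f\in\Mod_\nu(\Sigma^{+m})$ that extend to diffeomorphisms of
$C_m$ fixing the rest of $\partial C_m$ pointwise. Then $\mathcal C\subset E$.
\end{lemma}

\begin{proof}
Pushes of the $T_i$ and null foot pushes of the $y_i$ lie in $\mathcal C\cap E$. Let
$\mathbf y=\{y_1,\ldots,y_m\}$, and let $\mathbf y'$ be obtained by a band slide of $y_i$ over
$y_j$. Move the relevant foot of $y_j$ along the band and across $y_i$, and then return it to its
original position by a path that avoids $\mathbf y$. This is a foot push taking $\mathbf y'$ to
$\mathbf y$. Since $\nu$ is surjective on the complement of $\mathbf y$, the return path can be
chosen so that the push is null. Thus the $(\mathcal C\cap E)$-orbit of $\mathbf y$ contains all
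systems one band slide away from $\mathbf y$, and hence all meridian systems.

So it is enough to consider $f\in\mathcal C$ that preserves $\mathbf y$. Multiplying by an element
of $\mathcal C\cap\Mod(T^m)$, we can assume that $f$ preserves each $y_i$ and its feet. Cut along
$\mathbf y$ and cap all feet. The resulting mapping class of $\Sigma$ is trivial, because it
extends over $\Sigma\times[0,1]$ by a map fixing the rest of the boundary. Hence $f$ comes from a
framed pure braid of $2m$ discs in $\Sigma$.

The two feet of $y_i$ trace loops $u_i,v_i\in\pi_1(\Sigma)$. As $f$ preserves $\nu(z_i)=1$, we have
$\nu(u_i)=\nu(v_i)$. Multiplying by pushes of the $T_i$, we arrange that all $u_i=1$. Multiplying
by null foot pushes, we then arrange that all $v_i=1$. By induction on the number of strands and
the Birman exact sequence, such a braid is a product of pushes of single discs along loops that are
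trivial in $\pi_1(\Sigma)$. These are null foot pushes, so $f\in E$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stable}]
By a {\em cobordism} we mean a compact connected oriented $3$-manifold $V$ with
$\partial V=\partial(\Sigma\times[0,1])$, together with a map $V\to K(\Lambda,1)$ that agrees on
the boundary with the map given by $\nu$. We work up to diffeomorphisms and homotopies rel
boundary. Gluing $V$ to $\Sigma\times[0,1]$ gives a class $[V]\in\HH_3(\Lambda;\Z)$.

Define $C_m'$ like $C_m$, but using the $z_i$. The marking $\nu$ extends over both. For
$f\in\Mod_\nu(\Sigma^{+m})$, let $V(f)$ be the cobordism obtained by gluing the tops of $C_m$ and
$C_m'$ by $f$. Increasing $m$ stabilizes this Heegaard splitting without changing the cobordism. We
have $V(1)=\Sigma\times[0,1]$, and $V(f)$ is obtained from $V(1)$ by inserting the mapping cylinder
of $f$. With suitable orientations, it follows that $[V(f)]=\tau(f)$.

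\medskip\noindent
{\bf Step 1.} {\em Every cobordism with a Heegaard splitting has the form $V(f)$.}

The two sides are diffeomorphic to $C_m$ and $C_m'$, for the same $m$, relative to their
intersections with $\partial V$. On each side, the map to $K(\Lambda,1)$ is determined by its
values on the $m$ one-handles. By sliding we can make these values trivial, and then the gluing map
preserves~$\nu$.

Every class in $\HH_3(\Lambda;\Z)$ is represented by a closed connected oriented $3$-manifold,
since the map from oriented bordism to homology is an isomorphism in degree $3$ \cite{Co}. Taking
its connected sum with $\Sigma\times[0,1]$ and applying Step 1, we see that $\tau$ is surjective.

\medskip\noindent
{\bf Step 2.} {\em The coset $\theta(V)=fE\in P/E$ depends only on $V=V(f)$.}

By the Reidemeister--Singer theorem, two Heegaard splittings of $V$ become isotopic after
stabilization; see \cite[\S 2]{Ju} for the version with boundary. So if $V(f)\cong V(f')$, then
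after increasing $m$ we have $f'=f_1ff_2$, where $f_1$ and $f_2$ preserve $\nu$ and each extends
over one of the two compression bodies. Lemma \ref{lem:compression} applies to both bodies, since
an element of $\Mod(T^m)$ exchanges them. Thus $f_1,f_2\in E$, and $fE=f'E$ by Lemma
\ref{lem:normal}.

\medskip\noindent
{\bf Step 3.} {\em If $[V]=[V']$, then $\theta(V)=\theta(V')$.}

Again by \cite{Co}, the manifolds $V$ and $V'$ are bordant rel boundary over $K(\Lambda,1)$. Choose
a connected bordism built from handles of indices $1$, $2$, and $3$, attached in that order. All
intermediate levels are connected. A $3$-handle is an upside-down $1$-handle, so it suffices to
show that attaching a $1$-handle or a $2$-handle does not change $\theta$.

A $2$-handle performs surgery on a framed knot $\gamma$ that is trivial in $\Lambda$. Choose a
Heegaard splitting in which $\gamma$ is part of a spine of one side. Push $\gamma$ into the
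Heegaard surface, twisting it so that the surface framing differs from the given framing by one.
As in \cite{Li}, the surgery replaces $V(f)$ by $V(ft_\gamma^{\pm1})$. The maps to $K(\Lambda,1)$
agree because they agree outside a solid torus. Since $\gamma$ is null, $t_\gamma\in E$ by Lemma
\ref{lem:normal}.

A $1$-handle replaces $V$ by $V\#(S^1\times S^2)$. As $\pi_1(V)\to\Lambda$ is surjective, we can
move one attaching ball around a loop so that the new circle is trivial in $\Lambda$. The result is
then obtained by $0$-framed surgery on an unknot, which is the previous case.

\medskip
If $\tau(f)=0$, then Step 3 gives $\theta(V(f))=\theta(V(1))$, so $f\in E$. By Lemma \ref{lem:E},
$f\in E'$.
\end{proof}

\section{Trading conjugations}\label{sec:local}

Fix a surface $Y_0$ with a surjective marking by $G$, and let $c$ be as in Lemma \ref{lem:remove}.
For $m,k\geq 0$, define
\[\Sigma(m,k)=Y_0\bs B_1\bs\cdots\bs B_{13}\bs T^k,\qquad B_j=Z\bs T^c\bs T^m.\]
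The pieces are $Y_0$, the copies of $Z$, and the individual null handles. We call the $B_j$
{\em blocks}, the last $m$ handles of a block its {\em spare handles}, and the final $T^k$ the
{\em tail}. Put
\[\Gamma=\Mod_\mu(\Sigma(m,k)),\qquad N=\Torelli_\mu(\Sigma(m,k)),\qquad A_j=\Mod_\mu(B_j).\]
For a subset $F$ and a subgroup $A$ of a group, write $\langle F\rangle^A$ for the subgroup
generated by the $A$-conjugates of $F$. The purpose of this section is the following.

\begin{lemma}\label{lem:trade}
For all sufficiently large $m$ and all $k\geq 0$, there are finite sets $S=S^{-1}\subset\Gamma$ and
$F\subset N$ with the following properties.
\begin{itemize}
\item[(a)] Each $u\in S\cup F$ is supported on a subsum $\Sigma_{J(u)}$, where $J(u)$ meets at most
four blocks and contains at most three handles of the tail.
\item[(b)] The set $S$ generates $\Gamma$, the set $S\cap A_j$ generates $A_j$, and the normal
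closure of $F$ in $\Gamma$ is $N$.
\item[(c)] If $s\in S$ and $f\in F$, and $B_j$ meets neither $J(s)$ nor $J(f)$, then
$sfs^{-1}\in\langle F\rangle^{A_j}$.
\end{itemize}
\end{lemma}

We first apply Lemma \ref{lem:stable} to sums. A {\em standard sum} $\Sigma_I$ consists of $Y_0$
followed by copies of $Z$ and null handles in any order. The {\em type} of a set of pieces is the
ordered list of its members. We also choose a position after $Y_0$ in this list at which new
handles will be attached. Call $J\subset I$ {\em basic} if it consists of $Y_0$ and at most three
other pieces. It inherits a position from $I$.

\begin{lemma}\label{lem:basic}
Let $\nu_I$ denote either $\mu$ for all $I$, or $\bar\mu_{\Sigma_I}$ for all $I$. There are an
integer $m_0\geq 1$ and finite sets $\Omega_J\subset\Mod_{\nu_J}(\Sigma_J^{+m_0})$, depending only
on the type and position of the basic set $J$, with the following property. For every standard sum
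$\Sigma_I$, the group $P(\Sigma_I,\nu_I)$ is generated by the groups $\Mod(T^m)$ and the sets
$\Omega_J$ with $J\subset I$ basic.
\end{lemma}

\begin{proof}
Let $\Lambda_I$ be the image of $\nu_I$ and let $R_I$ be the kernel of $\mu$ on $\pi_1(\Sigma_I)$.
Use the subscript $0$ for $Y_0$. Since $\mu$ is surjective on $\pi_1(Y_0)$, we can multiply the
members of a free basis for each other piece by elements of $\pi_1(Y_0)$ so that they become
$\mu$-null. Then $R_I$ is the free product of $R_0$ with the free group on the conjugates of these
elements by a transversal for $R_0$ in $\pi_1(Y_0)$. So $R_I$ has a finite generating set each of
whose members involves $Y_0$ and at most one other piece. The commutators of these generators
normally generate $[R_I,R_I]$. In both cases, therefore, $\ker(\nu_I)$ is normally generated by the
groups $\ker(\nu_J)$ with $J$ basic, and each of these is normally finitely generated.

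We claim that $\HH_3(\Lambda_I;\Z)$ is generated by the images of the finitely generated groups
$\HH_3(\Lambda_J;\Z)$ with $J$ basic. This is clear when $\Lambda_I=G$. In the other case, the
description of $R_I$ gives $\Lambda_I=M_I\rtimes\Lambda_0$, where $M_I$ is a direct sum of finitely
generated free $\Z[G]$-modules, one for each piece other than $Y_0$. The group $\Lambda_0$ permutes
a basis of $M_I$. It therefore acts cellularly on the torus $K(M_I,1)$, whose cellular chain
complex is $\wedge^*M_I$ with zero differential. Hence
\[\HH_3(\Lambda_I;\Z)=\bigoplus_{i=0}^3\HH_{3-i}(\Lambda_0;\wedge^iM_I),\]
naturally in $I$. For $i\leq 3$, the module $\wedge^iM_I$ is a direct sum of submodules that each
involve at most three pieces. Also, $\Lambda_0$ is finitely generated and virtually abelian. The
claim follows.

Now let $\Omega_J$ consist of pushes of $T_1$ along a finite generating set for $\pi_1(\Sigma_J)$,
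foot pushes of $y_1$ along a finite normal generating set for $\ker(\nu_J)$, and finitely many
elements of $P(\Sigma_J,\nu_J)$ whose images under $\tau$ generate $\HH_3(\Lambda_J;\Z)$. The last
exist by Lemma \ref{lem:stable}. There are finitely many types and positions, so a single $m_0$
suffices. Applying Lemma \ref{lem:stable} to $\Sigma_I$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:trade}]
The order of the choices matters: we define $S$ and $F$ first and choose $m$ last. Take $m_0$ large
enough for both cases of Lemma \ref{lem:basic}. Take $r$ large enough for Lemma \ref{lem:copy} to
apply to $\Sigma_J^{+m_0}$ for every basic $J$. Put $d=1+c+m_0+r$, and assume $m\geq m_0+r$. Call a
set of pieces of $\Sigma(m,k)$ {\em small} if it is contained in the union of $Y_0$, three more
pieces, and the first $d$ pieces of one block. As $m$ and $k$ vary, only finitely many types of
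small sets occur.

For each such type $t$, choose a finite symmetric generating set $S_t$ for $\Mod_\mu(\Sigma_t)$ and
a finite set $F_t\subset\Torelli_\mu(\Sigma_t)$. Let $S$ and $F$ be the unions of the resulting
subsets of $\Gamma$, taken over all small sets. Then (a) holds. We choose the $F_t$ large enough
that the following two conditions hold for every $j$.
\begin{itemize}
\item[(F1)] $F$ contains a normal generating set for the subgroup $\Torelli_\mu(Z\bs T^c)$ of
$\Mod_\mu(Z\bs T^c)$, where $Z\bs T^c$ is the initial part of $B_j$.
\item[(F2)] Let $J$ be basic and contain no spare handle of $B_j$. Identify the new handles of
$\Sigma_J^{+m_0}$ with the first $m_0$ spare handles of $B_j$. Then the set $\Omega_J$ for
$\bar\mu_{\Sigma_J}$ is contained in $F\cdot A_j$.
\end{itemize}
Condition (F1) can be met by Lemma \ref{lem:close}(c). For (F2), apply Lemma \ref{lem:copy} using
the copy of $Z$ in $B_j$ and its first $m_0+r$ spare handles. For $p\in\Omega_J$, this gives
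$a\in A_j$ such that $pa^{-1}$ lies in $N$ and is supported on a small set. There are only finitely
many configurations, so the $F_t$ can be chosen independently of $m$ and $k$.

The pushes of a handle are generated by pushes supported on that handle and one other piece.
Repeated use of Lemma \ref{lem:remove}(a) therefore shows that $S\cap A_j$ generates $A_j$.
Repeated use of Lemma \ref{lem:remove}(b), together with (F1), gives
\begin{equation}\label{eq:block}
N\cap A_j\subset\langle F\rangle^{A_j}.
\end{equation}

\begin{claim}
Let $I$ contain $Y_0$ and no spare handle of $B_j$, and let $x\in\Mod_\mu(\Sigma_I)$. Suppose that
$m$ is large in terms of $x$, the type of $I$, and the position of the spare handles of $B_j$
relative to $I$. Then $x\in\langle S\rangle$. If $x\in N$, then $x\in\langle F\rangle^{A_j}$.
\end{claim}

By Lemma \ref{lem:basic} for $\mu$, the element $x$ is a word in $\Mod(T^{m'})$ and the sets
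$\Omega_J$, for some $m'\geq m_0$. If $m\geq m'$, we can read this equation in $\Gamma$, using the
spare handles of $B_j$ as the new handles. We have $\Mod(T^{m'})\subset A_j$, and each $\Omega_J$
is supported on a small set, so $x\in\langle S\rangle$.

If $x\in N$, then $x$ preserves $\bar\mu_{\Sigma_I}$. The same argument with this marking, together
with (F2), gives $x\in\langle F,A_j\rangle$. So $x=x'a$ with $x'\in\langle F\rangle^{A_j}$ and
$a\in A_j$. Both $x$ and $x'$ lie in $N$, so $a\in N\cap A_j$. The claim now follows from
\eqref{eq:block}.

\medskip
We apply the claim to two finite lists, neither of which depends on $m$ or $k$. The first consists
of the elements $sfs^{-1}$ in (c), with $I=\{Y_0\}\cup J(s)\cup J(f)$. Since $I$ has at most $2d+7$
pieces and $s$ and $f$ come from the fixed sets $S_t$ and $F_t$, only finitely many configurations
occur. This proves (c) for large $m$.

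For the second list, let $\Sigma_I=\Sigma(0,0)$ be the subsum that omits the tail and all spare
handles, and take $j=1$. The list consists of a finite generating set for $\Mod_\mu(\Sigma_I)$ and
a finite normal generating set for $\Torelli_\mu(\Sigma_I)$, which exists by Lemma
\ref{lem:close}(c). For large $m$, we conclude that $\Mod_\mu(\Sigma_I)\subset\langle S\rangle$ and
that $\Torelli_\mu(\Sigma_I)$ lies in the normal closure of $F$.

Finally, we can pass from $\Sigma(m,k)$ to $\Sigma_I$ by repeatedly deleting the last of more than
$c$ consecutive null handles. By Lemma \ref{lem:remove}, the group $\Gamma$ is generated by
$\Mod_\mu(\Sigma_I)$ and elements supported on two pieces, and $N$ is the normal closure of
$\Torelli_\mu(\Sigma_I)$. This proves (b).
\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

The last ingredient is purely algebraic.

\begin{lemma}\label{lem:commute}
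Let $\Gamma$ be generated by a finite set $S=S^{-1}$ and let $F\subset\Gamma$ be finite. Let
$A_1,\ldots,A_{13}$ be pairwise commuting subgroups such that $S\cap A_j$ generates $A_j$. Suppose
that each $u\in S\cup F$ is assigned a set $\beta(u)$ of at most four indices such that
\begin{itemize}
\item $u$ commutes with $A_j$ for $j\notin\beta(u)$, and
\item $sfs^{-1}\in\langle F\rangle^{A_j}$ for $s\in S$, $f\in F$, and
$j\notin\beta(s)\cup\beta(f)$.
\end{itemize}
Then $L=\langle F\rangle^{A_1\cdots A_{13}}$ is normal in $\Gamma$ and is finitely generated.
\end{lemma}

\begin{proof}
For a set $J$ of at least nine indices, put $A_J=\prod_{j\in J}A_j$ and
$L_J=\langle F\rangle^{A_J}$. For any $s\in S$ and $f\in F$, some $j\in J$ avoids
$\beta(s)\cup\beta(f)$, so $sfs^{-1}\in L_J$. Hence every $s\in S$ that commutes with $A_J$
normalizes $L_J$. In particular, $A_i$ normalizes $L_J$ for $i\notin J$, so $L_J=L$. Given
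$s\in S$, take $J$ to be the complement of $\beta(s)$. We find that $s$ normalizes $L$, so $L$ is
normal.

Write $|a|$ for word length in $A_j$ with respect to $S\cap A_j$. Choose $\lambda\geq 1$ such that
each of the finitely many elements $sfs^{-1}$ in the second hypothesis is a product of elements
$(bf'b^{-1})^{\pm1}$ with $f'\in F$, $b\in A_j$, and $|b|\leq\lambda$. Consider a generator
\[x=(a_1\cdots a_{13})f(a_1\cdots a_{13})^{-1},\qquad a_i\in A_i,\quad f\in F,\]
and call $\sum|a_i|^2$ the complexity of this expression.

Suppose that $|a_i|>\lambda^2$ for some $i$. Write $a_i=a_i's$ with $s\in S\cap A_i$ and
$|a_i'|=|a_i|-1$. Choose $j\neq i$ outside $\beta(s)\cup\beta(f)$. Since $a_j$ commutes with $f$
and with the other factors, it can be deleted from the expression for $x$. Now expand $sfs^{-1}$
using $A_j$. This writes $x$ as a product of generators and their inverses in which $a_i$ is
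replaced by $a_i'$, the factor $a_j$ is replaced by an element of length at most $\lambda$, and the
other factors are unchanged. Their complexities are smaller than that of $x$ by at least
$2|a_i|-1-\lambda^2>0$. By induction, $L$ is generated by the finitely many $x$ with all
$|a_i|\leq\lambda^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $\ell\geq 2$ from Lemma \ref{lem:pigeon} with $e=|G|$ and $k=1$. For $g\geq\ell$, splitting
off null handles gives $\Sigma_{g,n}\cong Y_0^{+(g-\ell)}$ with $Y_0\cong\Sigma_{\ell,n}$. The
marking is surjective on $Y_0$, and there are only finitely many possibilities for it. Choose $m$
so that Lemma \ref{lem:trade} holds for all of them, and put $h=\ell+13(|G|+c+m)$. For $g\geq h+3$,
sliding turns some of the null handles into copies of $Z$ and identifies $\Sigma_{g,n}$ with
$\Sigma(m,g-h)$ as a marked surface.

Let $\beta(u)$ be the set of indices of the blocks that meet $J(u)$. Each block consists of
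consecutive pieces, so the $A_j$ commute pairwise and $u$ commutes with $A_j$ for
$j\notin\beta(u)$. By Lemmas \ref{lem:trade} and \ref{lem:commute},
\[\Torelli_\mu(\Sigma_{g,n})=\langle F\rangle^{A_1\cdots A_{13}},\]
and this group is finitely generated.

Put $\Sigma_0=\Sigma(m,0)$. The $A_j$ are supported on $\Sigma_0$, and each element of $F$ is
supported on $\Sigma_0$ and at most three handles of the tail. So the subgroups in the theorem
generate. Each of them is isomorphic to $\Torelli_\mu(\Sigma(m,3))$, which is finitely generated by
the case $g=h+3$. Let $\kappa$ bound its number of generators over the finitely many choices
of~$Y_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Remove $n=b+1$ open discs from $X/G$, including one around each branch point. This gives a surface
$\Sigma=\Sigma_{g,n}$ with a surjective marking $\mu$ whose associated closed surface is $X$.
Assume that $g\geq h+3$, and let $N'$ be the kernel of the action of $\Mod_\mu(\Sigma)$ on
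$\HH_1(X;\Z)$. By Theorem \ref{thm:B} and Lemma \ref{lem:close}(b), the group $N'$ has $O(g^3)$
generators. By Lemma \ref{lem:close}(a), its image has bounded index in $\Torelli(X)^G$. This gives
the upper bound.

For the lower bound, isotopic equivariant diffeomorphisms of $X$ are equivariantly isotopic
\cite{MH}, so there is a homomorphism $\Torelli(X)^G\to\Torelli_g$. Follow it by the Johnson
homomorphism \cite{J1} to the free abelian group $\wedge^3H/H$, where $H=\HH_1(X/G;\Z)$. The
Torelli group of the null subsurface $T^{g-h}$ lifts to $\Torelli(X)^G$, and it maps onto the image
of $\wedge^3\HH_1(T^{g-h};\Z)$. So $\Torelli(X)^G$ has a free abelian quotient of rank at least
$\binom{2g-2h}{3}-2g$. This exceeds $g^3$ for large $g$.

Finally, let $\mathbf G$ be the centralizer of $G$ in the algebraic group $\Sp(\HH_1(X;\Q))$. By
Theorem \ref{thm:looijenga}, the quotient $\Mod(X)^G/\Torelli(X)^G$ is an arithmetic subgroup of
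$\mathbf G$. The representation $\rho_W$ comes from a representation of $\mathbf G$ defined over
$\Q$, and $\ker(\rho_W)/\Torelli(X)^G$ is an arithmetic subgroup of the kernel of that
representation. This quotient and $\Torelli(X)^G$ are both finitely generated, and hence so is
$\ker(\rho_W)$.
\end{proof}

\end{document}
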